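\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsfonts}
\newtheorem{lemma}{{\bf Lemma}}[section]
\newtheorem{theorem}{{\bf Theorem}}[section]
\newtheorem{proposition}{{\bf Proposition}}[section]
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cL}{{\cal L}}
\newcommand{\ii}{{\rm i}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\title{The spectral gap of a random sub-Laplacian on $SU(N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $H_1,\ldots,H_r$ be independent traceless GUE matrices of size $N$, let $\partial_{H_1},\ldots,\partial_{H_r}$ be the left invariant vector fields which they define on $SU(N)$, and let $\cL=-\sum_i\partial_{H_i}^2$. We prove that, for every fixed $r$ larger than an absolute constant, almost surely for all large $N$, the spectral gap of $\cL$ on the whole of $L^2(SU(N))$ is attained in the defining representation:
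$$\operatorname{gap}(\cL)=\lambda_{\min}(H_1^2+\cdots+H_r^2)\longrightarrow(\sqrt r-1)^2 .$$
We also show that, for a quantum system with an arbitrary drift, driven by white noise through $H_1,\ldots,H_r$, the gap of the $q$-th moment does not depend on $q$. Banchi, Burgarth and Kastoryano had argued by a mean field computation that this property should be typical.
\end{abstract}

\noindent{\it Mathematics Subject Classification (2020)}: 60B20, 60B15, 22E30, 46L54.\\
\noindent{\it Key words}: Random matrices, sub-Laplacian, spectral gap, strong convergence, unitary designs.

\section{Introduction}
Haagerup and Thorbj\o rnsen \cite{HT} proved that the norm of a polynomial in independent GUE matrices $H_1,\ldots,H_r$ converges to the norm of the same polynomial in a semicircular system. In particular,
\begin{equation}\label{MP}
\lim_{N\to\infty}\lambda_{\min}(H_1^2+\cdots+H_r^2)=(\sqrt r-1)^2\quad a.s.,
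\end{equation}
the left edge of a Marchenko-Pastur law. Once their traces are removed, which does not affect \eqref{MP}, the matrices $\ii H_i$ belong to the Lie algebra of $SU(N)$, and so they act in all its representations. Put
$$\partial_Hf(g)=\frac{d}{dt}\Big|_{t=0}f(ge^{\ii tH}),\qquad \cL=-\sum_{i=1}^r\partial_{H_i}^2 .$$
The sub-Laplacian $\cL$ splits into blocks $L^\rho$ indexed by the irreducible representations $\rho$. Its gap is the infimum of $\lambda_{\min}(L^\rho)$ over all nontrivial $\rho$. The matrix in \eqref{MP} is one of these infinitely many blocks.

Norms in large representations have mostly been studied for $r$ Haar unitaries. Bordenave and Collins \cite{BC} obtained strong convergence in tensor representations of bounded or slowly growing degree. Magee and de la Salle \cite{MS} reached the dimension $\exp(N^a)$ for $a<1/42$, and Chen, Garza-Vargas and van Handel \cite{CGH} extended this to $a<1/3$. Estimates which cover all the representations are of two other kinds. For algebraic generators there is a gap, which may depend on $N$ (\cite{BG}, \cite{BS}). For Pauli rotations and for random circuits there are explicit, and in some cases exact, gaps (\cite{HLT}, \cite{BH}, \cite{DF}), but these walks move in a number of directions which grows with $N$.

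We determine the gap of $\cL$ with a bounded number of directions. There is an absolute constant $r_0$ such that, for $r\ge r_0$, almost surely for all large $N$,
\begin{equation}\label{goal}
\operatorname{gap}(\cL)=\lambda_{\min}(H_1^2+\cdots+H_r^2).
\end{equation}
This is an identity of the same type as Aldous' spectral gap conjecture for the symmetric group, proved in \cite{CLR}. For driven quantum systems the question was raised by Banchi, Burgarth and Kastoryano \cite{BBK}. They found a solvable chain in which the gap of the $q$-th moment is independent of $q$, showed by examples that this can fail, and gave a mean field argument that it is typical. We prove it for $r\ge r_0$ random controls and every drift. The precise statements are in Theorem \ref{main}.

Representations of bounded degree are easy to treat. The point is to show that, for any given $A$, one has $L^\rho\ge Ar$ in all the remaining ones when $r$ is large. A union bound is not available for infinitely many representations, and their dimensions are eventually much larger than $e^{N^2}$, the speed at which the $H_i$ concentrate. The argument has four steps.

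\vspace{.3cm}\noindent{\bf Step 1: A cone.} We consider the matrices which are unusually close to being orthogonal to one half of the family. This cone carries no probability measure which is almost invariant under the flows of the other half.

\vspace{.3cm}\noindent{\bf Step 2: Large representations.} If the Casimir eigenvalue of $\rho$ exceeds a large multiple of $N^2$, a vector of small energy produces such a measure. This disposes of all these representations at once.

\vspace{.3cm}\noindent{\bf Step 3: Moments of the trace.} By a Gaussian duality, Step 1 also bounds the moments of $|\tr g|$ under the heat kernel, up to an order proportional to $N^2$.

\vspace{.3cm}\noindent{\bf Step 4: Intermediate representations.} A master equation shows that the trace of an alternating word in two independent diffusions is very small. A character bound and a union bound then treat the representations of dimension at most $e^{CN^2}$.

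\vspace{.3cm}
Section 2 fixes the notations and treats bounded degrees. Sections 3 to 6 carry out the four steps, and Section 7 contains the main theorem.

\section{Notations and preliminaries}
The letters $c,C$ denote positive absolute constants whose values may change. Any dependence on a parameter is shown by a subscript. Parameters such as $r,m,s,A$ are fixed first, and $N$ is always large in terms of them. An event holds {\it with overwhelming probability} (w.o.p.) if its complement has probability exponentially small in $N$.
\begin{itemize}
\item $\Tr$ and $\tr$ are the trace and the normalized trace on any finite dimensional space, $\|\cdot\|$ is the operator norm and $\|\cdot\|_2$ the Hilbert-Schmidt norm. On $M_N(\C)$ we use $\langle K,K'\rangle=\tr(K^*K')$ and the associated norm $|K|$. Lipschitz constants refer to this norm.
\item $\h$ is the Euclidean space of traceless Hermitian matrices, $(E_a)$ is an orthonormal basis of $\h$, and $u\cdot\xi=\Ad(u)\xi=u\xi u^*$.
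\item A {\it GUE matrix} $H$ is a centered Gaussian vector in $\h$ with covariance $N^{-2}\,{\rm id}$. We have $\|H\|\le3$ w.o.p., and each moment of $\|H\|$ is bounded in $N$. The Poincar\'e inequality reads ${\rm Var}f(H)\le N^{-2}\E|\nabla f(H)|^2$.
\item For a unitary representation $\rho$ of $SU(N)$ and $K\in\h$, the Hermitian operator $X_K$ is defined by $\rho(e^{\ii tK})=e^{\ii tX_K}$. To a finite family $(H_i)$ we attach $L^\rho=\sum_iX_{H_i}^2$. By the Peter-Weyl theorem, $\cL$ is a direct sum of copies of the $L^\rho$ with $\rho$ irreducible.
\item $\pi_{p,q}(g)=g^{\otimes p}\otimes\bar g^{\otimes q}$.
\item For $\rho$ irreducible with highest weight $\lambda=\sum_{j=1}^{N-1}a_j\omega_j$, we write $\chi$ for its character and $d=d_\lambda$ for its dimension. Its {\it degree} $k$ and its Casimir eigenvalue $\kappa$ are
$$k=\sum_ja_j\min(j,N-j),\qquad \kappa=\E X_H^2=N^{-2}\sum_aX_{E_a}^2 .$$
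\item The total variation distance is $\|\nu-\nu'\|_{TV}=\sup_B|\nu(B)-\nu'(B)|$.
\end{itemize}
If $V$ is Haar distributed in $U(N)$ and $f$ is $\ell$-Lipschitz, then (see \cite[Chapter 5]{M})
\begin{equation}\label{conc}
\PP(|f(V)-\E f|\ge x)\le Ce^{-cN^2x^2/\ell^2},\qquad \|f(V)-\E f\|_{L^p}\le\frac{C\ell\sqrt p}{N}\quad(p\ge1).
\end{equation}
For Hermitian $L,L'$ and an integer $n\ge1$, we have the Golden-Thompson inequality in the form (see \cite{Ar})
\begin{equation}\label{GT}
\tr e^{-n(L+L')}\le\tr(e^{-L}e^{-L'})^n .
\end{equation}
We shall also use that $d_\lambda$ increases with each $a_j$, and that $d_{\lambda+\mu}\le d_\lambda d_\mu$. In the usual coordinates $\lambda_1\ge\cdots\ge\lambda_N$, where $a_j=\lambda_j-\lambda_{j+1}$, the representation $\rho$ embeds in a product of symmetric powers of $\C^N$ and of its dual, so that
\begin{equation}\label{rows}
d_\lambda\le\prod_i\binom{N-1+|\lambda_i|}{|\lambda_i|}.
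\end{equation}

\begin{lemma}\label{weights}
\begin{enumerate}
\item An irreducible $\rho$ occurs in some $\pi_{p,q}$ with $p+q=k$. Moreover $\kappa\ge k/2$, $|\kappa-k|\le k^2/N$ and $d\le2^{N^2+k}$.
\item For a fixed integer $K\ge2$, the condition $k\ge2K^2$ implies $d\ge N^{K-1}$.
\item The sum of $d^{-3}$ over the nontrivial irreducible representations is $O(N^{-2})$.
\end{enumerate}
\end{lemma}
{\bf Proof:} 1. Choose the coordinates so that $\lambda_{\lfloor N/2\rfloor+1}=0$. Then $\sum|\lambda_i|=k$, which gives the embedding and, by \eqref{rows}, the bound on $d$. The bounds on $\kappa$ follow from the formula
$$N\kappa=\sum_ja_j\,j(N-j)+\sum_i(\lambda_i-\bar\lambda)^2,\qquad\bar\lambda=N^{-1}\sum_i\lambda_i .$$
2. Passing to the dual if necessary, assume $\sum_{j\le N/2}ja_j\ge K^2$. If $a_j\ge1$ for some $j\in[K,N/2]$, then $d\ge\binom NK$. Otherwise $\lambda_1-\lambda_l\ge K$ for all $l\ge K$, and Weyl's formula gives $d\ge\prod_{l=K}^N(1+K/(l-1))\ge c_KN^K$.

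\noindent 3. Each such $d$ is at least $N$, and there are at most $n$ irreducible representations of dimension at most $n$, by \cite{GLM}. $\Box$

\begin{lemma}\label{small}
Let $H,H_1,\ldots,H_r$ be independent GUE matrices.
\begin{enumerate}
\item Let $|s|\le1$ and $\pi=\pi_{p,q}$, with $p+q=k$ fixed. Then w.o.p.
$$\Big\|\frac1r\sum_{i=1}^r\pi(e^{\ii sH_i})-\E\,\pi(e^{\ii sH})\Big\|\le\frac{6k}{\sqrt r}.$$
\item Let $k_0$ and $\eps>0$ be given. If $r$ is large enough, then w.o.p. $\|L^\rho/r-\kappa\|\le\eps$ for all irreducible $\rho$ of degree at most $k_0$.
\end{enumerate}
\end{lemma}
{\bf Proof:} 1. Let $Z_i$ be independent complex Ginibre matrices with entries of variance $1/N$, and let $c_i$ be unitaries of size $N^{k-1}$. By \cite[Theorem 3.3]{HT0}, the matrix $S=r^{-1/2}\sum Z_i\otimes c_i$ satisfies $\E\exp(tS^*S)\le\exp(4t+4t^2/N)$ for $0\le t\le N/2$. Taking the trace with $t=\sqrt N$ gives $\E\|S\|^2\le5$.

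Put $f=\sum_i\pi(e^{\ii sH_i})$. The Maurey-Pisier inequality \cite[Theorem 2.2]{P} states that $\E\|f-\E f\|\le\frac{\pi}{2}\E\|df(H')\|$, where $H'=(H_i')$ is an independent copy of the family. By Duhamel's formula, $df(H')$ is a sum of $k$ terms, one for each tensor factor. Up to a factor of modulus $|s|$ and a complex conjugation, each is an average of operators $\sum_i(v_iH'_iw_i)\otimes c_i$, with unitaries $v_i,w_i,c_i$ independent of $H'$. By Jensen's inequality, the expected norm can only increase if we restore the traces, that is, replace $H_i'$ by $(Z_i+Z_i^*)/\sqrt2$. Since $v_iZ_iw_i$ and $v_iZ_i^*w_i$ are Ginibre matrices,
$$\E\|f-\E f\|\le\tfrac{\pi}{2}\,k\sqrt{10r}\le5k\sqrt r .$$
The function $\|f-\E f\|$ is $k\sqrt{rN}$-Lipschitz, and Gaussian concentration concludes.

\noindent 2. We have $|x^2-2s^{-2}(1-\cos sx)|\le s^2x^4$ and $\|X_H\|\le k_0\|H\|$. By the first part, w.o.p. $\|L^\rho/r-\kappa\|\le12k_0s^{-2}r^{-1/2}+Cs^2k_0^4$. Choose $s$ small and then $r$ large. $\Box$

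\section{A cone without almost invariant measures}
Fix $s\in(0,1]$ and let $H_1,\ldots,H_m,Y_1,\ldots,Y_m$ be independent GUE matrices. Let $\Sigma$ be the list of the $2m$ unitaries $e^{\pm\ii sH_i}$, and let $\E_u$ denote the average over $u\in\Sigma$. Set
$$\cC=\Big\{\xi\in\h\setminus\{0\}:\ \sum_{i=1}^m\langle\xi,Y_i\rangle^2\le\frac{m|\xi|^2}{24N^2}\Big\}.$$
If $\cC$ carried an almost invariant measure, we could grow a tree inside it. We first show that the leaves of such a tree fill a positive proportion of the dimensions of $\h$. The tree has only $O(N^2)$ edges, so it can then be excluded by a counting argument of Peierls type.

\subsection{Spreading along a tree}
For an integer $\ell\ge1$, put $M_j=2^{\lfloor j/\ell\rfloor}$ and let $J$ be the first index with $M_J\ge N^2$. Consider the rooted tree of height $J$ in which every vertex of generation $j<J$ has $M_{j+1}/M_j$ children. It has at most $4\ell N^2$ edges.

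A {\it labelling} assigns an element of $\Sigma$ to each edge. A labelling and a vector $\xi\in\h$ at the root determine a vector $\xi_v$ at each vertex $v$: along an edge labelled $u$, the child receives the image under $\Ad(u)$ of the vector of its parent. Summing over generation $j$, we put
$$\sigma_j=\frac1{M_j}\sum_v\xi_v\otimes\xi_v,\qquad\varrho_j=\frac1{M_j}\sum_v\xi_v^2 .$$
Thus $\sigma_j$ is a positive operator on $\h$, $\varrho_j$ is a positive $N\times N$ matrix, and $\Tr\sigma_j=\tr\varrho_j=|\xi|^2$. A random labelling is {\it admissible} if, given the earlier generations, the labels of each generation are independent and take each value with probability at most $4/(2m)$.

\begin{lemma}\label{tree}
There are $\ell$ and $K$, depending only on $s$, such that for all large $m$ the following holds w.o.p. in $H_1,\ldots,H_m$. For every root vector $\xi$ and every admissible labelling, the mean of $\|\sigma_J\|_2$ over the labelling is at most $K|\xi|^2/N$.
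\end{lemma}
{\bf Proof:} Assume $|\xi|=1$. Let $g=e^{\ii sH}$ with $H$ a GUE matrix. By invariance, $\E g=\alpha_1$ and $\E\Ad(g)|_\h=\alpha_2$ are scalars. By Wigner's theorem, $\alpha_1$ has a limit in $[1/2,1)$. By the Poincar\'e inequality,
$$\alpha_2=\frac{N^2\E|\tr g|^2-1}{N^2-1}=\alpha_1^2+O(N^{-2}).$$
For a positive operator $T$, any $U$ and $0<\alpha<1$, one has
$$UTU^*\le\alpha T+(1-\alpha)^{-1}(U-\alpha)T(U-\alpha)^*.$$
Hence, with $\E_j$ the expectation given the first $j$ generations,
\begin{align*}
\E_j\varrho_{j+1}&\le\alpha_1\varrho_j+\frac4{1-\alpha_1}\E_u(u-\alpha_1)\varrho_j(u-\alpha_1)^*,\\
\E_j\sigma_{j+1}&\le\alpha_2\sigma_j+\frac4{1-\alpha_2}\E_u(\Ad u-\alpha_2)\sigma_j(\Ad u-\alpha_2)^*.
\end{align*}
We work on the event of Lemma \ref{small}.1 for the representations with $p+q\le4$. Replacing the average over $u$ by the expectation over $g$ then changes the two averages by at most $Cm^{-1/2}|\varrho_j|$ and $Cm^{-1/2}\|\sigma_j\|_2$, in the norms $|\cdot|$ and $\|\cdot\|_2$ respectively.

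The first Gaussian expectation equals $(\alpha_2-\alpha_1^2)\varrho_j+1-\alpha_2$. Its norm is at most $2$, because $|\varrho_j|\le\sqrt N$. For the second one, let $B,\zeta\in\h$. The gradient of $H\mapsto\langle B,g\cdot\zeta\rangle$ has norm at most $|[B,g\cdot\zeta]|$, so that
$${\rm Var}\langle B,g\cdot\zeta\rangle\le4N^{-2}\,\E\tr(B^2g\zeta^2g^*).$$
The quadratic form of the second expectation is therefore at most $4N^{-2}\tr(B^2\varrho')$, where $\varrho'=\E\,g\varrho_jg^*$. The form $\tr(B^2\varrho')$ is that of the operator $B\mapsto(\varrho'B+B\varrho')/2$, whose Hilbert-Schmidt norm is at most $N|\varrho'|\le N|\varrho_j|$. This norm is monotone on positive operators, so the second expectation has norm at most $4|\varrho_j|/N$.

Given generation $j$, both $\sigma_{j+1}$ and $\varrho_{j+1}$ are averages of $M_{j+1}$ independent terms, of norm at most $1$ and $\sqrt N$ respectively. Let $x_j$ and $y_j$ be the root mean squares of $\|\sigma_j\|_2$ and $|\varrho_j|$. For some $\omega<1$ depending only on $s$, and all large $m$, we have shown that
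$$y_{j+1}\le\omega y_j+C_s+(N/M_{j+1})^{1/2},\qquad x_{j+1}\le\omega x_j+C_sy_j/N+M_{j+1}^{-1/2},$$
with $y_0\le\sqrt N$ and $x_0=1$. Choose $\ell$ with $\omega^\ell\le1/2$. Then $\sum_{i\le j}\omega^{j-i}M_i^{-1/2}\le C_sM_j^{-1/2}$. This gives first $y_j\le C_s(1+\sqrt{N/M_j})$ and then $x_j\le C_s(N^{-1}+M_j^{-1/2})$. Take $j=J$. $\Box$

\subsection{Escape from the cone}
\begin{proposition}\label{cone}
For every $s\in(0,1]$ there is $m=m(s)\ge100$ such that, w.o.p., $\max_i\|Y_i\|\le3$ and every probability measure $\nu$ on $\h$ satisfies
\begin{equation}\label{escape}
\E_u\|u\cdot\nu-\nu\|_{TV}+\nu(\h\setminus\cC)\ge\frac13 .
\end{equation}
\end{proposition}
{\bf Proof:} Condition on matrices $H_i$ for which Lemma \ref{tree} holds. Let $\Gamma$ be the lattice generated by the vectors $E_a/(20N)$. Consider all the operators $\sigma_J$ obtained from a labelling and a root $\xi'\in\Gamma$ with $3/4\le|\xi'|\le5/4$, and let ${\cal S}$ be the set of those with $\|\sigma_J\|_2\le6K/N$. By a volume bound on the number of roots, ${\cal S}$ has at most $C^{N^2}(2m)^{4\ell N^2}$ elements. It is independent of the $Y_i$.

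If the $\gamma_l$ are independent standard Gaussian variables and $w_l\ge0$, then $\sum w_l\gamma_l^2$ falls below its mean by $x$ with probability at most $\exp(-x^2/4\sum w_l^2)$; see \cite[Lemma 1]{LM}. Each $\sigma\in{\cal S}$ has $\Tr\sigma\ge1/2$. So the inequality
\begin{equation}\label{bad}
N^2\sum_i\langle\sigma Y_i,Y_i\rangle\le m/4
\end{equation}
has probability at most $\exp(-cmN^2/K^2)$. As $K$ and $\ell$ do not depend on $m$, we can choose $m$ so that, w.o.p., \eqref{bad} fails for all $\sigma\in{\cal S}$. We assume this, together with $\max\|Y_i\|\le3$.

Call a set ${\cal A}\subset\cC$ a {\it core} if each $\xi\in{\cal A}$ satisfies $u\cdot\xi\in{\cal A}$ for at least a quarter of the $u\in\Sigma$. We claim that every core is empty. Otherwise, by scaling, some core ${\cal A}$ contains a unit vector $\xi$. Put $\xi$ at the root, and choose each label uniformly among those which keep the vector in ${\cal A}$. This labelling is admissible.

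We now round at random, as in \cite{Li}. Independently of the labelling and of each other, we move the coordinates of $\xi$ to adjacent multiples of $1/(20N)$, without changing their means. We obtain $\xi'\in\Gamma$ with $|\xi'-\xi|\le1/20$ and with covariance at most $1/(1600N^2)$. Let $\sigma$ be the operator $\sigma_J$ given by the same labelling and the root $\xi'$. The leaves issued from $\xi$ lie in $\cC$, so the left side of \eqref{bad} has mean at most $m/24+9m/1600\le m/12$. By Lemma \ref{tree}, $\|\sigma\|_2$ has mean at most $2K/N$. By Markov's inequality, some realization belongs to ${\cal S}$ and satisfies \eqref{bad}. This proves the claim.

Let $\cC_0=\cC$, and let $\cC_{n+1}$ be the set of $\xi\in\cC_n$ with $u\cdot\xi\in\cC_n$ for at least a quarter of the $u\in\Sigma$. Since $\Sigma$ is finite, $\bigcap\cC_n$ is a core, hence empty. Let $n(\xi)$ be the first $n$ with $\xi\notin\cC_n$. For $\xi\in\cC$, at least three quarters of the $u$ satisfy $n(u\cdot\xi)<n(\xi)$. Draw $\xi$ from $\nu$ and $u$ from $\Sigma$, and let $P$ be the probability of this inequality. Then $P\ge\frac34\nu(\cC)$. As $\Sigma$ is symmetric, the opposite strict inequality has probability at least $P-\E_u\|u\cdot\nu-\nu\|_{TV}$. Thus
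$$\tfrac32\nu(\cC)\le2P\le1+\E_u\|u\cdot\nu-\nu\|_{TV},$$
which implies \eqref{escape}. $\Box$

\vspace{.3cm}
In Section 4 and in Subsections 5.1 and 5.2, we take $m=m(s)$ and fix matrices for which Proposition \ref{cone} holds. The operator $L^\rho$ is then that of the whole family of $2m$ matrices.

\section{Large representations}
\begin{proposition}\label{large}
There are absolute constants $\eps_1,C_0>0$ such that $L^\rho\ge\eps_1m/s^2$ for every irreducible $\rho$ with $\kappa\ge C_0N^2$.
\end{proposition}
{\bf Proof:} Suppose that a unit vector $v$ satisfies $\langle L^\rho v,v\rangle\le\eps_1m/s^2$. We build a measure from $v$ by a simultaneous noisy measurement of all the $X_{E_a}$, in the manner of Arthurs and Kelly \cite{AK}.

Let $\delta\in(0,1)$ be a small absolute constant and put $C_0=\delta^{-4}$. Let $\psi^2$ be the density of $\delta H$ on $\h$; in this proof, $\E$ is the integral in $x$ against $\psi^2$. Set
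$$\Psi_v(x)=\psi(x)\rho(e^{\ii x})v,\qquad\nu_v(dy)=\|\widehat\Psi_v(y)\|^2dy,$$
with the unitary Fourier transform on $\h$. The map $v\mapsto\widehat\Psi_v$ is an isometry, and $\Psi_{\rho(u)v}(x)=\rho(u)\Psi_v(u^{-1}\cdot x)$. Therefore $\nu=\nu_v$ is a probability measure, $u\cdot\nu=\nu_{\rho(u)v}$, and
\begin{equation}\label{inv}
\E_u\|u\cdot\nu-\nu\|_{TV}\le\E_u\|\rho(u)v-v\|\le\sqrt{\eps_1}.
\end{equation}

Write $D_K$ for the derivative in $x$ in the direction $K$. We have
$$D_K\rho(e^{\ii x})=\ii\rho(e^{\ii x})X_{J_xK},\qquad J_x=\int_0^1\Ad(e^{-\ii\theta x})\,d\theta .$$
The operator $J_x$ is a contraction of $\h$, with
$$J_xx=x,\qquad\|J_x-1\|\le\|x\|,\qquad|D_{K'}(J_xK)|\le\|K\|\,|K'|.$$
By invariance $\E J_x$ is a scalar $\alpha$, and $\alpha\in[1/2,1]$ if $\delta$ is small. For every linear map $T$ of $\h$, a singular value decomposition gives
\begin{equation}\label{cas}
\sum_aX_{TE_a}^2\le\|T\|^2N^2\kappa .
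\end{equation}
By Plancherel's formula,
\begin{equation}\label{plan}
\int\langle y,K\rangle^2d\nu=\|D_K\Psi_v\|^2=\frac{N^2|K|^2}{4\delta^2}+\E\|X_{J_xK}v\|^2 ;
\end{equation}
the cross term vanishes because $X_{J_xK}$ is Hermitian. The vector $X_{J_xK}v$ has mean $\alpha X_Kv$. By the Poincar\'e inequality and \eqref{cas}, its variance is at most $\delta^2\|K\|^2\kappa$. Since $\kappa\ge\delta^{-4}N^2$, we get
\begin{equation}\label{thin}
\int\sum_i\langle y,Y_i\rangle^2d\nu\le\frac{9mN^2}{4\delta^2}+\frac{\eps_1m}{s^2}+9\delta^2m\kappa\le13\delta^2m\kappa .
\end{equation}
On the other hand, summing \eqref{plan} over the basis gives $\int|y|^2d\nu\ge N^2\kappa/4$.

The fourth moment $\int|y|^4d\nu$ is the squared $L^2$ norm of
$$\sum_aD_{E_a}^2\Psi_v=\rho(e^{\ii x})\Big[\sum_aD_{E_a}^2\psi-\frac{\ii N^2}{\delta^2}\psi X_x-\psi\sum_aX_{J_xE_a}^2+\ii\psi X_{B(x)}\Big]v,$$
where $B(x)=\sum_aD_{E_a}(J_xE_a)$. Here $B(x)$ is $N^2$ times the mean of $D_H(J_xH)$ over a GUE matrix $H$, so $|B(x)|\le CN^2$. Using \eqref{cas} for the last two, we see that the four terms have norms at most
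$$CN^4/\delta^2,\qquad N^2\sqrt\kappa/\delta,\qquad N^2\kappa,\qquad CN^3\sqrt\kappa .$$
Each is at most $CN^2\kappa$, with $C$ independent of $\delta$. By the Paley-Zygmund inequality, the invariant set $O=\{|y|^2\ge N^2\kappa/8\}$ has measure at least some $c_1>0$ which does not depend on $\delta$.

On $O\setminus\cC$ we have $\sum_i\langle y,Y_i\rangle^2\ge m\kappa/192$, so \eqref{thin} gives $\nu(O\setminus\cC)\le2500\delta^2$. Apply \eqref{escape} to $\nu$ conditioned on $O$. With \eqref{inv}, this yields $c_1/3\le\sqrt{\eps_1}+2500\delta^2$, which is false for small $\delta$ and $\eps_1$. $\Box$

\section{Moments of the trace}
\subsection{A small ball estimate}
Let $u_1,u_2,\ldots$ be independent, each equal to $1$ with probability $1/2$ and otherwise uniform in $\Sigma$.

\begin{lemma}\label{rank}
Let $w_1,w_2,\ldots$ be i.i.d. random unitaries, independent of the $u_j$. Put $x_j=u_1w_1\cdots u_{j-1}w_{j-1}u_j$ and
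$$S=\sum_{j=1}^n\sum_{i=1}^m(x_j\cdot Y_i)\otimes(x_j\cdot Y_i).$$
There is an absolute $c_0\in(0,1)$ such that $\E\det(1+S)^{-1/2}\le4e^{-c_0n}$ for $1\le n\le N^2$.
\end{lemma}
{\bf Proof:} Let $Z$ be a standard Gaussian vector in $\h$, with law $\gamma$, and let $F(Z)=\exp(-\frac12\sum_i\langle Z,Y_i\rangle^2)$. Then
$$\det(1+S)^{-1/2}=\int\prod_{j=1}^nF(x_j^{-1}\cdot Z)\,d\gamma .$$
The complement of $O=\{|Z|^2\ge N^2/2\}$ contributes at most $e^{-cN^2}$. On $L^2(O,\gamma)$, define ${\cal P}f(Z)=\E f(u_1^{-1}\cdot Z)$ and ${\cal Q}f(Z)=\E f(w_1^{-1}\cdot Z)$. These are contractions, and $0\le{\cal P}\le1$. The expected contribution of $O$ is
$$\langle1,F({\cal QP}F)^{n-1}1\rangle\le\|{\cal P}F\|^{n-1}.$$
It is enough to show that $\|{\cal P}F\|^2\le1-\eps$ with $\eps=1/100$.

Suppose that $\|{\cal P}Ff\|^2>1-\eps$ for a unit vector $f$, and put $\varphi=Ff$. Then $\|\varphi\|^2>1-\eps$. On $O\setminus\cC$ we have $F\le e^{-m/96}\le1/2$, and it follows that $\int_{O\setminus\cC}|\varphi|^2d\gamma\le\eps/3$. Moreover
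$$\tfrac14\E_u\|\varphi\circ\Ad u-\varphi\|^2=\langle(1-{\cal P})\varphi,\varphi\rangle\le\|\varphi\|^2-\|{\cal P}\varphi\|^2\le\eps .$$
For the probability measure proportional to $|\varphi|^2\gamma$, the left side of \eqref{escape} is thus at most $2\sqrt{1/99}+1/297<1/3$, a contradiction. $\Box$

\vspace{.3cm}
Let $\eta\in(0,1)$, and let $b_{ji}$ ($j\le n$, $i\le m$) be independent centered Gaussian variables of variance $\eta^2/n$, independent of the $u_j$. Put
$$B_j=\sum_ib_{ji}Y_i,\qquad g_j=u_1e^{\ii B_1}\cdots u_je^{\ii B_j}.$$

\begin{lemma}\label{ball}
There is $\eta$, depending only on $m$, such that for $1\le n\le N^2$ and every unitary $z$,
$$\PP(|g_n-z|\le2\eta^2)\le9e^{-c_0n/2}.$$
\end{lemma}
{\bf Proof:} Let $h$ be an independent copy of $b$, let $D_j=\sum_ih_{ji}Y_i$, and let $g'_j$ be defined like $g_j$ with $b'=b+h$ in place of $b$. Put
$$x_j=g'_{j-1}u_j,\qquad R_j=g_j(g'_j)^{-1},\qquad\zeta=\sum_{j=1}^nx_j\cdot D_j .$$
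Taylor's formula gives $e^{\ii B_j}e^{-\ii(B_j+D_j)}=1-\ii D_j+{\cal E}_j$, with $\|{\cal E}_j\|\le C(\|B_j\|^2+\|D_j\|^2)$. Hence
\begin{equation}\label{rec}
R_j-R_{j-1}=-\ii R_{j-1}(x_j\cdot D_j)+R_{j-1}(x_j\cdot{\cal E}_j),\qquad R_0=1 .
\end{equation}
Outside an event of probability at most $e^{-n}$, we have $\sum b_{ji}^2\le4m\eta^2$. Condition on such a value of $b$ and on the $u_j$. Then $\sum\|{\cal E}_j\|$ has $L^2$ norm at most $C_m\eta^2$. The matrices $R_{j-1}$ and $x_j$ depend only on the $h_{li}$ with $l<j$, so the first term on the right of \eqref{rec} is a martingale difference. It follows that $\E|R_j-1|^2\le C_m\eta^2$ for all $j$, and then that
$$\E\Big|\sum_j(R_{j-1}-1)(x_j\cdot D_j)\Big|^2\le C_m\eta^4 .$$
So $|R_n-1+\ii\zeta|\le C_m\eta^2$ with conditional probability at least $1/2$. If also $|g_n-z|\le2\eta^2$, then $\zeta$ lies within $C_m\eta^2$ of $\ii(z(g_n')^{-1}-1)$, and hence of the orthogonal projection $\zeta_0$ of this matrix on $\h$. Thus
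$$\PP(|g_n-z|\le2\eta^2)\le e^{-n}+2\,\PP(|\zeta-\zeta_0|\le C_m\eta^2).$$

We estimate the last probability by conditioning on $b'$ and the $u_j$ instead. This determines $\zeta_0$ and the $x_j$, while the $h_{ji}$ become independent Gaussian variables of variance $\eta^2/2n$. So $\zeta$ is Gaussian with covariance $\eta^2S/2n$, where $S$ is as in Lemma \ref{rank} with $w_j=e^{\ii(B_j+D_j)}$. Whatever its mean, the conditional expectation of $\exp(-n\eta^{-2}|\zeta-\zeta_0|^2)$ is at most $\det(1+S)^{-1/2}$. Therefore
$$\PP(|\zeta-\zeta_0|\le C_m\eta^2)\le4\exp(C_m^2\eta^2n-c_0n),$$
and we choose $\eta$ with $C_m^2\eta^2\le c_0/2$. $\Box$

\subsection{The number of small eigenvalues}
\begin{proposition}\label{count}
There are an absolute $\eps_2>0$, and constants $c_s\in(0,1)$ and $p_s$, with the following property. For $p_s\le p\le N^2$, the proportion $\theta$ of the eigenvalues of $L^{\pi_{p,p}}$ which lie in $[0,\eps_2m/s^2]$ is at most $e^{-c_sp}$.
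\end{proposition}
{\bf Proof:} Write $\pi=\pi_{p,p}$ and $L=L^\pi$. Take $\eta$ from Lemma \ref{ball} and $n=2\lfloor\eta^4p/2\rfloor$. For large $p_s$ we have $n\ge m/s^2$. The operators $P=\E\pi(u_1)$ and $Q=\E\pi(e^{\ii B_1})$ are Hermitian contractions, with
$$P\ge0,\qquad1-P\le\frac{s^2}{4m}L,\qquad1-Q\le\frac{\eta^2}{2n}L .$$
A unit vector $v$ in the spectral subspace considered thus satisfies $\|P^{1/2}v-v\|\le\sqrt{\eps_2}$ and $\|Qv-v\|\le\sqrt{\eps_2}$. So $\langle P^{1/2}QP^{1/2}v,v\rangle\ge1-3\sqrt{\eps_2}$, and we define $\eps_2$ by $1-3\sqrt{\eps_2}=e^{-c_0/4}$. As $n$ is even, the min-max principle gives
$$\theta e^{-c_0n/4}\le\tr(PQ)^n=\E|\tr g_n|^{2p}.$$
If $|\tr g_n|\ge1-\eta^4/2$, then $g_n$ is within $\eta^2$ of a scalar unitary, and so within $2\eta^2$ of one of $C\eta^{-2}$ fixed scalars. By Lemma \ref{ball},
$$\E|\tr g_n|^{2p}\le e^{-\eta^4p}+C\eta^{-2}e^{-c_0n/2}.$$
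Hence $\theta\le C\eta^{-2}e^{-c_0n/4}$, which proves the proposition. $\Box$

\subsection{Moments under the heat kernel}
For any finite family in $\h$, let $\mu_t$ be the law at time $t$ of the diffusion with generator $-\cL$ started at $1$, so that $\int\rho\,d\mu_t=e^{-tL^\rho}$. Put
$$\beta(t,p)=\Big(\int|\tr g|^{2p}d\mu_t\Big)^{1/2p}=\big(\tr e^{-tL^{\pi_{p,p}}}\big)^{1/2p}.$$
This quantity decreases with $t$ and is unchanged if the whole family is conjugated.

\begin{proposition}\label{moments}
Let $\eta_0\in(0,1/2)$ and $A>0$. There are $r_1$, $p_0$ and $\delta>0$ such that a family of $r_1$ independent GUE matrices satisfies w.o.p.
\begin{equation}\label{good}
\beta\Big(\frac p{Ar_1},p\Big)\le\eta_0\qquad\mbox{for all integers }p\in[p_0,\delta N^2].
\end{equation}
\end{proposition}
{\bf Proof:} Let $s$ be chosen below, and put $t_p=c_ss^2p/(\eps_2m)$. By Proposition \ref{count}, a family of $2m$ matrices satisfies w.o.p. $\beta(t_p,p)^{2p}\le2e^{-c_sp}$. Thus $\beta(t_p,p)\le e^{-c_s/4}$ for $p_0\le p\le N^2$, if $p_0$ is large.

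We claim that, for each $j\ge0$ and $\eps>0$, there is $\delta>0$ such that a family of $2^{j+1}m$ matrices satisfies w.o.p.
$$\beta(t_p,p)\le\exp(-2^jc_s/4)+\eps\qquad(p_0\le p\le\delta N^2).$$
To pass from $j$ to $j+1$, split the family into two halves, with heat kernels $\mu',\mu''$ and moments $\beta',\beta''$ at time $t_p$. Conjugating the second half by an independent Haar unitary $V$ does not change the law of the family. After this conjugation, \eqref{GT} gives
$$\beta(t_p,p)\le f(V):=\Big(\iint|\tr(uVvV^*)|^{2p}d\mu'(u)\,d\mu''(v)\Big)^{1/2p}.$$
The function $\tr(uVvV^*)$ is $2$-Lipschitz in $V$, with mean $\tr u\,\tr v$. By \eqref{conc} and Minkowski's inequality, $\E_Vf\le\beta'\beta''+C\sqrt p/N$. The function $f$ is also $2$-Lipschitz. By \eqref{conc}, it exceeds its mean by a fixed amount with probability exponentially small in $N^2$. A union bound over $p$ proves the claim.

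Take $\eps=\eta_0/2$ and the first $j$ with $\exp(-2^jc_s/4)\le\eta_0/2$. Then $2^jc_s\le8\log(2/\eta_0)$. With $r_1=2^{j+1}m$, we obtain
$$t_p\le\frac{16\log(2/\eta_0)\,s^2}{\eps_2}\cdot\frac p{r_1}.$$
The constant $c_s$ has disappeared and $\eps_2$ is absolute. So $t_p\le p/(Ar_1)$ if $s$ is small enough. $\Box$

\section{Intermediate representations}
In this section $\rho$ is irreducible and nontrivial, with $\kappa<C_0N^2$. We write
$$\Lambda=\log d,\qquad R=\max(1,N^2/\Lambda).$$
By Lemma \ref{weights}, $\log N\le\Lambda\le C_1N^2$ for an absolute constant $C_1\ge1$.

\subsection{A character bound}
Avni, Glazer, Keevash and Lifshitz \cite{AGKL} prove $|\chi(g)|\le d^{1-\eps}$ for all characters, with $\eps$ of order $\log(1/|\tr g|)/\log N$ when $|\tr g|\ge1/N$. We need a constant exponent under a hypothesis which weakens as $d$ grows, and we give a direct proof.

\begin{lemma}\label{char}
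If $g\in SU(N)$ and $|\tr g|\le\frac12R^{-1/4}$, then $|\chi(g)|/d\le e^{-c\Lambda}$.
\end{lemma}
{\bf Proof:} Let $w=V^*gV$ with $V$ Haar distributed, and let $\Delta_j$ be the leading principal minor of $w$ of size $j$, so that $|\Delta_j|\le1$. The diagonal coefficient of $\rho(w)$ at a highest weight vector is $\prod\Delta_j^{a_j}$, and its mean is $\chi(g)/d$.

We discard the factors with $j>N/2$, and from now on $\lambda$ denotes the partition $\sum_{j\le N/2}a_j\omega_j$. Passing first to the dual of $\rho$ if necessary, we have
$$\log d_\lambda\ge\Lambda/2,\qquad|\chi(g)|/d\le\E\phi,\qquad\phi=\prod_{j\le N/2}|\Delta_j|^{a_j}.$$
Recall that
\begin{equation}\label{second}
\E|w_{12}|^2=\frac{N(1-|\tr g|^2)}{N^2-1},\qquad\E|w_{11}|^2=\frac{1+N|\tr g|^2}{N+1}.
\end{equation}
Put $\Lambda_1=N\sum_i\log(1+\lambda_i/N)$, and let $\delta$ be a small absolute constant.

\vspace{.2cm}\noindent{\it First case: $\Lambda_1\ge\delta\Lambda$.} Let $h=\lfloor N/2\rfloor$, and let $B$ be the lower left $(N-h)\times h$ block of $w$. If $B_j$ is the lower left $(N-j)\times j$ block, then $|\Delta_j|^2=\det(1-B_j^*B_j)\le\exp(-\|B_j\|_2^2)$. Hence
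$$\phi\le\exp\Big(-\frac12\sum_i\lambda_i\|Be_i\|^2\Big).$$
By \eqref{second}, $\E\|B\|_2^2\ge3N/16$. By \eqref{conc}, $\|B\|_2^2\ge N/8$ except with probability $Ce^{-cN^2}$. In that case, since $\|B\|\le1$, we have $B^*B\ge\frac18\Pi$ for a projection $\Pi$ of rank at least $N/16$.

The law of $B$ is invariant under right multiplication by $U(h)$. So we may replace the $e_i$ by the columns $x_i$ of an independent Haar unitary. Let $i\le N/32$. Given $B$ and the previous columns, $x_i$ is uniform on the sphere of a space of dimension $h'\le N$, which meets the range of $\Pi$ in dimension at least $N/32$. Let $\Pi'$ be the projection on this intersection and $\gamma$ a standard complex Gaussian vector in the space. Jensen's inequality in the radial variable gives, for $b\ge0$,
$$\E e^{-b\|\Pi x_i\|^2}\le\E e^{-b\|\Pi'\gamma\|^2/h'}\le(1+b/N)^{-N/32}.$$
As the $\lambda_i$ decrease, we conclude that
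$$\E\phi\le Ce^{-cN^2}+\prod_{i\le N/32}\Big(1+\frac{\lambda_i}{16N}\Big)^{-N/32}\le Ce^{-cN^2}+e^{-c\Lambda_1},$$
which is enough.

\vspace{.2cm}\noindent{\it Second case: $\Lambda_1<\delta\Lambda$.} Let $\mu_i=\min(\lambda_i,N)$, write $\mu=\sum a'_j\omega_j$, and put $k'=\sum ja'_j$. We have $a'_j\le a_j$ and $k'\le2\Lambda_1\le2\delta\Lambda$. By \eqref{rows},
$$\log d_{\lambda-\mu}\le\sum_{\lambda_i>N}N\log(e\lambda_i/N)\le3\Lambda_1,$$
so $\log d_\mu\ge\Lambda/4$. Define
$$y_j=\log_+\min(N/j,\ Nj/k'),\qquad S=\sum_jja'_jy_j .$$
We claim that
\begin{equation}\label{dimS}
\log d_\mu\le3k'+2S .
\end{equation}
Each fundamental weight $\omega_j$ with $j\ge\sqrt{k'}$ contributes at most $\log\binom Nj\le j(1+y_j)$. To the partition formed by the others we apply \eqref{rows}, together with
$$\log\binom{N-1+b}{b}\le b\log(1/z)+2Nz\qquad(0<z\le1/2).$$
In row $i$ we take $z=z_i=\frac12\min(1,(k'/Ni)^2)$. Then $\sum_i2Nz_i\le2k'$, and $\sum_{i\le j}\log(1/z_i)\le j(1+2y_j)$ for $j<\sqrt{k'}$. This proves \eqref{dimS}, and so $S\ge\Lambda/10$ for small $\delta$.

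If $y_j>0$, then $e^{y_j}\le N/\sqrt{k'}$. Hence $S\le N\sqrt{k'}$ and $\Lambda\le10N\sqrt{k'}$, and the hypothesis implies $|\tr g|\le e^{-y_j/4}$ for every $j$. Let $\Gamma_j\le1$ be $j^{-1/2}$ times the Hilbert-Schmidt norm of the upper left $j\times j$ block of $w$. The inequality of arithmetic and geometric means gives $|\Delta_j|\le\Gamma_j^{\,j}$. By \eqref{second}, $\E\Gamma_j^2\le|\tr g|^2+2j/N$, and $\Gamma_j$ is $2\sqrt{N/j}$-Lipschitz in $V$. So by \eqref{conc},
$$\|\Gamma_j\|_{L^{k'}}\le\min\Big(1,\ |\tr g|+\sqrt{2j/N}+C\sqrt{k'/(Nj)}\Big)\le Ce^{-y_j/4}.$$
H\"older's inequality now gives
$$\E\phi\le\prod_j\|\Gamma_j\|_{L^{k'}}^{ja'_j}\le C^{k'}e^{-S/4}\le e^{-\Lambda/50}$$
for small $\delta$. $\Box$

\subsection{The master equation}
We use an integration by parts identity and close it with a variance estimate, as is done for resolvents in \cite{HT} and \cite{CD}. The identity is the Schwinger-Dyson equation for Haar measure (see \cite{CGM}).

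\begin{lemma}\label{word}
There is an absolute $\eta_0\in(0,1/2)$ with the following property. Consider two families, with heat kernels $\mu',\mu''$, which both satisfy $\beta(t,p)\le\eta_0$. Let $u_j\sim\mu'_t$, $v_j\sim\mu''_t$ and a Haar unitary $V$ be independent, and put
$$\tilde v_j=Vv_jV^*,\qquad W=u_1\tilde v_1\cdots u_n\tilde v_n .$$
Then $\|\E_V\tr W\|_{L^{2p}}\le e^{-2n}$ for $1\le n\le\frac34\log N$.
\end{lemma}
{\bf Proof:} Write $W=P_j\tilde v_jQ_j$. For Hermitian $K$, differentiate $\E_V\Tr(KW)$ under the change $V\to e^{\ii\theta K}V$. We get $\sum_j\E_V\Tr(KP_j[K,\tilde v_j]Q_j)=0$. Summing over a Hermitian orthonormal basis of $M_N(\C)$ gives the master equation
\begin{equation}\label{master}
\E_V\tr W=\sum_{j=1}^n\E_V[\tr P_j\,\tr(\tilde v_jQ_j)]-\sum_{j=1}^{n-1}\E_V[\tr(P_j\tilde v_j)\,\tr Q_j].
\end{equation}
Each trace is $2n$-Lipschitz in $V$. By \eqref{conc}, all the expectations on the right may be factorized at a total cost of $Cn^3/N^2$.

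Let $b_n$ be the supremum of $\|\E_V\tr W\|_{L^{2p}}$ when the $2n$ independent letters are drawn from $\mu'$ and $\mu''$ at arbitrary times $\ge t$. Let $b_0\le\eta_0$ be the corresponding supremum for a single letter. By cyclicity and the semigroup property, $\tr P_j$ and $\tr(\tilde v_jQ_j)$ are traces of such words, with $j-1$ and $n-j$ pairs of letters. In each term of \eqref{master}, the two factors involve disjoint sets of letters. Therefore
$$b_n\le\sum_{j=0}^{n-1}b_jb_{n-1-j}+\sum_{j=1}^{n-1}b_jb_{n-j}+Cn^3/N^2 .$$
If $b_j\le\eta_0e^{-2j}(j+1)^{-2}$ for $j<n$, the two sums are at most $C\eta_0^2e^{-2n}(n+1)^{-2}$. In our range, $n^5e^{2n}=o(N^2)$. So the same bound holds for $j=n$ if $\eta_0$ is a small absolute constant. $\Box$

\subsection{The smallest eigenvalue}
\begin{proposition}\label{inter}
For every $A>0$ there are $r_2$ and $k_0$ such that, with probability $1-O(N^{-2})$, a family of $r_2$ independent GUE matrices satisfies $L^\rho\ge Ar_2/4$ for all irreducible $\rho$ with $k\ge k_0$ and $\kappa<C_0N^2$.
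\end{proposition}
{\bf Proof:} Take $\eta_0$ from Lemma \ref{word}, and then $r_1,p_0,\delta$ from Proposition \ref{moments}. Call a block of $r_1$ matrices {\it good} if it satisfies \eqref{good}. For a small constant $\delta'\le\delta/C_1$, put
$$n=\lceil\tfrac14\log R\rceil+1,\qquad p=\lfloor\delta'\Lambda/n\rfloor,\qquad t=\frac p{Ar_1}.$$
Then $n\le\frac34\log N$ and $p\le\delta N^2$. By Lemma \ref{weights}.2, once $\delta'$ is fixed we can choose $k_0$ so that $p\ge\max(p_0,1)$. In particular $np\ge\delta'\Lambda/2$.

Fix two good blocks and conjugate the second one by a Haar unitary $V$. For their union, \eqref{GT} gives
$$\E_V\tr e^{-ntL^\rho}\le\E|\chi(W)|/d,$$
with $W$ as in Lemma \ref{word}. By that lemma and Markov's inequality, $|\E_V\tr W|\le e^{-n}\le e^{-1}R^{-1/4}$ except with probability $e^{-2np}$. By \eqref{conc}, $|\tr W-\E_V\tr W|\le R^{-1/4}/8$ except with probability
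$$C\exp(-cN^2R^{-1/2}/n^2)\le C\exp(-cN^2/R)\le Ce^{-c\Lambda}.$$
Since $e^{-1}+1/8<1/2$, Lemma \ref{char} applies outside these two events. So, for $\delta'$ small,
$$\E_V\tr e^{-ntL^\rho}\le e^{-2np}+Ce^{-c\Lambda}\le e^{-np}.$$

Now take $2^{j+1}$ independent blocks, and let $\Omega$ be the event that all are good. We claim that
\begin{equation}\label{square}
\E\big[1_\Omega\tr e^{-ntL^\rho}\big]\le e^{-2^jnp}.
\end{equation}
The case $j=0$ has just been proved, because the law of a block and its goodness are invariant under conjugation. The same invariance and Schur's lemma show that $\E[1_\Omega e^{-ntL^\rho}]$ is a scalar. As in \cite{AW}, we apply \eqref{GT} to two independent halves, and see that doubling the number of blocks squares the bound. This proves \eqref{square}.

Choose $j$ with $2^j\delta'\ge16$, and let $r_2=2^{j+1}r_1$. Then $ntAr_2/4=2^{j-1}np\ge4\Lambda$, and Markov's inequality gives
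$$\PP\big(\Omega\cap\{\lambda_{\min}(L^\rho)\le Ar_2/4\}\big)\le d\,e^{-2^{j-1}np}\le d^{-3}.$$
The event $\Omega$ does not depend on $\rho$ and holds w.o.p. We sum over $\rho$ using Lemma \ref{weights}.3. $\Box$

\section{The spectrum of $\cL$}
\subsection{Representations of high degree}
\begin{proposition}\label{all}
For every $A>0$ there is $k_0$ such that, for each sufficiently large $r$, with probability $1-O(N^{-2})$,
$$L^\rho\ge Ar\qquad\mbox{for all irreducible $\rho$ of degree at least $k_0$.}$$
\end{proposition}
{\bf Proof:} Apply Proposition \ref{large} with $s$ so small that $\eps_1/s^2\ge4A$, and Proposition \ref{inter} with $8A$ in place of $A$. Each gives a block size for which $L^\rho$ is at least $2A$ times this size: the first for $\kappa\ge C_0N^2$, the second for the other $\rho$ with $k\ge k_0$. If $r$ exceeds a block size, disjoint blocks of that size cover at least half of the family. The operators of the blocks add up, and the remaining terms are positive. $\Box$

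\subsection{The main theorem}
Let $\Delta=-N^{-2}\sum_a\partial_{E_a}^2$ be the bi-invariant Laplacian, whose block at $\rho$ is $\kappa$. Given a drift $H_0\in\h$ and independent real Brownian motions $W^1,\ldots,W^r$, consider the Stratonovich equation
$$dU_t=\ii\Big(H_0\,dt+\sum_{i=1}^rH_i\circ dW^i_t\Big)U_t,\qquad U_0=1 .$$
The mean of $\pi_{q,q}(U_t)$ over the noise is $e^{-t{\cal G}_q}$, where ${\cal G}_q=\frac12L^{\pi_{q,q}}-\ii X_{H_0}$. Let $\gamma_q$ be the smallest real part of an eigenvalue of ${\cal G}_q$ on the orthogonal complement of the invariant vectors. This is the Liouvillean gap of \cite{BBK}.

\begin{theorem}\label{main}
For each $N$, let $H_1,\ldots,H_r$ be independent GUE matrices. There is an absolute constant $r_0$ such that, for every $r\ge r_0$, almost surely for all large $N$:
\begin{enumerate}
\item The gap of $\cL$ on $L^2(SU(N))$ equals $\lambda_{\min}(H_1^2+\cdots+H_r^2)$, and it is attained only in the defining representation and its dual. Consequently it converges to $(\sqrt r-1)^2$.
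\item For every drift $H_0\in\h$ and every $q\ge1$, we have $\gamma_q=\gamma_1$. Moreover, for all $t\ge0$,
$$\Big\|e^{-t{\cal G}_q}-\int_{SU(N)}\pi_{q,q}(g)\,dg\Big\|\le e^{-7rt/8}.$$
\end{enumerate}
Finally, for every $\eps>0$ there is $r(\eps)$ such that, for every $r\ge r(\eps)$, almost surely for all large $N$,
\begin{equation}\label{resolvent}
\big\|(1+\cL/r)^{-1}-(1+\Delta)^{-1}\big\|_{L^2\to L^2}\le\eps .
\end{equation}
\end{theorem}
{\bf Proof:} Use Proposition \ref{all} with $A=3$ and $k_0\ge3$. For the degrees below $k_0$, use Lemma \ref{small}.2 and the bound $|\kappa-k|\le k^2/N$. The failure probabilities are summable in $N$. So, for $r\ge r_0$, almost surely for all large $N$, the spectrum of $L^\rho/r$ lies in
$$[3/4,5/4]\ \mbox{ if }k=1,\qquad[7/4,9/4]\ \mbox{ if }k=2,\qquad[11/4,\infty)\ \mbox{ if }k\ge3 .$$
The representations of degree $1$ are the defining one and its dual, and there $L^\rho$ is $\sum H_i^2$ or its transpose. With \eqref{MP}, this proves the first assertion.

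The center of $SU(N)$ acts trivially in $\pi_{q,q}$. Hence the only nontrivial constituent of degree at most $2$ is the adjoint representation, which occurs for every $q\ge1$. The real part of an eigenvalue of $\frac12L^\rho-\ii X_{H_0}$ lies between the extreme eigenvalues of $\frac12L^\rho$. It is therefore at most $9r/8$ in the adjoint representation, and at least $11r/8$ in all the other nontrivial constituents. Thus $\gamma_q=\gamma_1$. Off the invariant vectors the Hermitian part of ${\cal G}_q$ is at least $7r/8$, which gives the norm bound.

For \eqref{resolvent}, use Proposition \ref{all} with $A=1/\eps$ and $k_0\ge2/\eps$. In a representation of degree at least $k_0$, both resolvents lie between $0$ and $\eps$. In the others, their difference has norm at most $\|L^\rho/r-\kappa\|\le\eps$, by Lemma \ref{small}.2. $\Box$

\vspace{.5cm}\noindent{\bf Remark:} The proof spends independent matrices at several places, and the constant $r_0$ which it gives is large. We do not know whether \eqref{goal} holds for every $r\ge2$, or whether $\gamma_q=\gamma_1$ is typical with a single control. The proof also uses the whole one-parameter groups $e^{\ii tY_i}$. It therefore does not answer the question of Gamburd, Jakobson and Sarnak \cite{GJS} on the gap of finitely many Haar distributed elements.

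\end{document}
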